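\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\ip}[1]{\langle#1\rangle}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\smin}{\sigma_{\min}}

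\begin{document}

\title[Global stability of non-uniform stratifications]{Sharp decay of internal waves in non-uniform stratifications and global stability for the inviscid Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35B35, 35B40, 76B55, 76B70}
\keywords{inviscid Boussinesq system, internal waves, global regularity, asymptotic stability}

\begin{abstract}
We consider a stably stratified fluid in the plane whose buoyancy frequency is constant far above and far below, varies in between, and forms no waveguide. We show that internal waves in such a fluid decay like $t^{-1}$ in a time averaged sense, and that this rate is sharp. For a linear stratification the rate is only $t^{-1/2}$. We then prove that the corresponding rest states of the $2d$ inviscid Boussinesq system are nonlinearly asymptotically stable: every small, smooth and localized perturbation exists for all time and scatters. No dissipation, symmetry or analyticity is assumed. The result covers monotone transitions between two stratifications, as well as profiles arbitrarily close to the linear one, for which stability is known only up to times of order $\epsilon^{-2}$.
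\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article rests on a decay estimate for internal gravity waves in a fluid whose stratification depends on height, that is, for solutions of
\[
 \partial_t^2\Delta\psi+N(y)^2\,\partial_x^2\psi=0,\qquad \psi:\R^+\times\R^2\to\R .
\]
If the buoyancy frequency is constant, say $N=1$, this equation factors into the two groups $e^{\pm R_1t}$ generated by the Riesz transform. Elgindi and Widmayer \cite{EW} showed that these decay like $t^{-1/2}$ and no faster. The slow rate is due to waves with a horizontal wave vector, whose group velocity vanishes. We show that for a large class of non-constant $N$ these waves are suppressed by reflection, and that the rate improves to $t^{-1}$.

This gain is enough to pass from long-time to global-in-time stability in the nonlinear problem, which we now describe.

\subsection{The Inviscid Boussinesq System}
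The velocity $u$, pressure $p$ and density $\varrho$ of a planar, inviscid fluid under gravity satisfy, in the Boussinesq approximation,
\begin{equation}\label{eq:bouss}
\begin{cases}
 \partial_tu+u\cdot\nabla u+\nabla p=-\varrho\, e_2,\\
 \partial_t\varrho+u\cdot\nabla\varrho=0,\\
 \div u=0 .
\end{cases}
\end{equation}
Every profile $\varrho=\bar\varrho(y)$ with $u=0$ is a stationary solution. It is called stably stratified if $N^2:=-\bar\varrho\,'>0$. The basic question is whether such a state is in fact stable when there is neither viscosity nor diffusion.

Smooth solutions of \eqref{eq:bouss} exist locally in time \cite{CN}, and can develop small scales \cite{KPY}. Singularities are known to form from $C^{1,\alpha}$ data near unstable stratifications \cite{EP}. Near a stable stratification, energy estimates control a perturbation of size $\epsilon$ up to times of order $\epsilon^{-1}$. For the linear profile $\bar\varrho=-y$, dispersion was used in \cite{EW} to reach $\epsilon^{-4/3}$; see \cite{Wan,JK} for data that are less regular or not localized. The longest known time scale is $\epsilon^{-2}$, due to Jurja and Widmayer \cite{JW}. It is the limit of what the standard energy estimate allows when amplitudes decay like $t^{-1/2}$. Analogous results with rotation were obtained in \cite{DMX}, and the time scale $\epsilon^{-2}$ also appears near stratified Couette flow \cite{BBCD}. Global regularity in the inviscid, stably stratified setting is described as a central open problem in \cite{BFM}, and it is noted in \cite{JW} that for general steady states even the linearized dynamics are not fully understood.

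Global stability is known once some dissipation is added (see for example \cite{CCL}). It is also known for some inviscid models with stronger dispersion, such as the $\beta$-plane equation \cite{PW} and the rotating $3d$ Euler equations \cite{GPW,RT}.

\subsection{Non-Uniform Stratifications}
We study profiles whose buoyancy frequency $N\in C^\infty(\R)$ is positive and satisfies
\begin{equation}\label{H}\tag{H}
 N'\in C_c^\infty(\R),\qquad N'\not\equiv0,\qquad (y-y_0)N'(y)\ge0\ \text{ for some }y_0\in\R .
\end{equation}
The last condition says that no layer is more strongly stratified than the fluid on both sides of it. Such a layer would act as a waveguide. There are two typical examples. One is a monotone transition between two constant values of $N$, as at the tropopause. The other is a linear stratification containing a partly mixed layer, $N=1-c\chi(y)$, where $\chi\geq 0$ is a bump function with a single maximum and $c>0$ is as small as we like.

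Writing $\varrho=\bar\varrho+\rho$ turns \eqref{eq:bouss} into
\begin{equation}\label{eq:pert}
\begin{cases}
 \partial_tu+u\cdot\nabla u+\nabla p=-\rho\,e_2,\\
 \partial_t\rho+u\cdot\nabla\rho=N^2u_2,\\
 \div u=0 .
\end{cases}
\end{equation}
Our main result, Theorem \ref{thm:main}, states that \emph{under \eqref{H}, every sufficiently small, smooth and localized perturbation gives rise to a global smooth solution of \eqref{eq:pert}}. If the data have size $\epsilon$, this solution stays of size $\epsilon$, scatters to a linear wave, and obeys
\[
 \Big(\frac1T\int_T^{2T}\norm{(u,\rho)(t)}_{W^{1,\infty}}^2\,dt\Big)^{1/2}\lesssim\frac{\epsilon}{T},\qquad T\ge1 .
\]
No nonzero solution in this class decays faster. To our knowledge this is the first proof of global asymptotic stability of a stratified rest state of \eqref{eq:bouss} under all small localized perturbations. The linear profile itself is not covered.

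The proof combines three facts. First, the generalized eigenfunctions of the linearized problem vanish at the frequencies where the group velocity does. This parallels the vanishing at zero energy of the distorted Fourier transform for a generic one-dimensional potential, which is exploited for instance in \cite{GPR}. Second, although \eqref{eq:pert} is not scale invariant, a scaling vector field on the spectral side commutes with the linear flow and can be used in the quasilinear energy estimates. Vector fields on the distorted Fourier side were introduced for wave equations in \cite{DK}, and the scaling field is central in \cite{GPW,JW}. Third, the nonlinearity is a Poisson bracket. As with Klainerman's null forms \cite{Kl}, it gains a factor $\abs{(x,y)}^{-1}$ when written in terms of vector fields. As a result we need neither normal forms nor an analysis of resonances.

\subsection{Plan of the Article}
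Section \ref{sec:disp} treats the linearized equations. There we construct the eigenfunctions, prove the dispersive estimate (Proposition \ref{prop:disp}), bound the waves emitted by a source (Proposition \ref{prop:source}), and show that the decay rate is sharp (Proposition \ref{prop:sharp}).

Section \ref{sec:energy} contains the energy estimates. In section \ref{sec:global} we state and prove the global stability result, Theorem \ref{thm:main}.

\subsubsection*{Notation}
We write $z=(x,y)$, $\ip{a}=(1+\abs a^2)^{1/2}$, $r=\ip z$, $\nabla^\perp=(-\partial_y,\partial_x)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. The scaling field $S=z\cdot\nabla$ acts on vectors componentwise, and $\Gamma$ stands for any of $\partial_x,\partial_y,S$. By $\Gamma^{\le k}f$ and $S^{\le k}f$ we mean the collection of all such derivatives of order at most $k$. Constants may depend on $N$. Throughout,
\[
 \delta=10^{-3}.
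\]
For a frequency $\mu>0$ we put $D=\mu\partial_\mu$. We write $A\preceq B$ if $A\le C\ip\mu^CB$, where $C$ depends only on $N$, on the kernel under consideration and on the number of derivatives applied to it.

The map $(u,\rho)\mapsto\ell^{-1}(u,\rho)(t,\ell z)$ replaces $N(y)$ by $N(\ell y)$ in \eqref{eq:pert}. After a translation and a dilation we may therefore assume that $y_0=0$ and that $N'$ is supported in $(-1,1)$. We set $N_\pm=N(\pm1)$ and $N_*=\max N_\pm=\max N$.

\section{Dispersion}\label{sec:disp}
Let $W=(u,\rho)$ and let $\mathbb P$ be the Leray projection, acting on the velocity component. Then \eqref{eq:pert} reads
\begin{equation}\label{eq:W}
 \partial_tW=\cL W+\mathbb PQ,\qquad \cL W=\big(-\mathbb P(\rho e_2),\,N^2u_2\big),\qquad Q=-u\cdot\nabla W .
\end{equation}
The operator $\cL$ is bounded and skew-adjoint on the space $\cH$ of square integrable pairs with $\div u=0$, normed by $\norm W_{\cH}^2=\int\abs u^2+N^{-2}\abs\rho^2$.

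\subsection{Generalized Eigenfunctions}
We diagonalize $\cL$ by means of solutions of $-\Delta E=\mu^2N^2E$. For $\mu>0$ and $\abs\lambda\le N_*$ put
\begin{gather*}
 \xi=\mu\lambda,\qquad \sigma_\pm=(N_\pm^2-\lambda^2)^{1/2}\in[0,\infty)\cup i[0,\infty),\qquad \eta_\pm=\mu\sigma_\pm,\\
 \smin=\min\abs{\sigma_\pm},\qquad \kappa=\abs{\sigma_+}+\abs{\sigma_-}+\mu,\qquad q(y)=\mu^2(N(y)^2-\lambda^2).
\end{gather*}
The parameter $\lambda$ will be the time frequency, and we call $\abs\lambda=N_\pm$ the thresholds. Note that $\abs{\partial_\lambda\sigma_\pm}\lesssim\smin^{-1}$ and that $\smin^{-1}\in L^p(d\lambda)$ for every $p<2$.

The function $e^{i\xi x}w(y)$ solves $-\Delta E=\mu^2N^2E$ if and only if $w''+qw=0$. We call $w$ outgoing if $\pm w'=i\eta_\pm w$ near $\pm\infty$. Hypothesis \eqref{H} enters through the following lemma.

\begin{lemm}\label{lem:ode}
For all $F\in L^2(-3,3)$ and $g_\pm\in\mathbb C$, the problem
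\[
 -w''-qw=F\ \text{ on }(-3,3),\qquad \pm w'(\pm3)-i\eta_\pm w(\pm3)=g_\pm
\]
has a unique solution, and
\[
 \norm w_{L^\infty}\lesssim\frac{\ip\mu^3}{\mu\kappa}\big(\norm F_{L^2}+\abs{g_+}+\abs{g_-}\big).
\]
\end{lemm}

\begin{proof}
It suffices to prove the bound. Let $w_*=\norm w_{L^\infty}$ and $F_*=\norm F_{L^2}+\abs{g_+}+\abs{g_-}$. Multiplying by $\bar w$ and taking imaginary and real parts gives
\begin{gather}
 \sum_\pm\Re\eta_\pm\abs{w(\pm3)}^2=O(F_*w_*),\label{eq:im}\\
 \int\big(\abs{w'}^2-q\abs w^2\big)+\sum_\pm\Im\eta_\pm\abs{w(\pm3)}^2=O(F_*w_*).\label{eq:re}
\end{gather}
Since $yq'\ge0$, we have the Morawetz inequality
\[
 \big(y(\abs{w'}^2+q\abs w^2)\big)'\ge\abs{w'}^2+q\abs w^2-6\abs F\abs{w'} .
\]
At $y=\pm3$ we have $\abs{w'}^2+q\abs w^2=2(\Re\eta_\pm)^2\abs w^2+O(\mu F_*w_*+F_*^2)$. We integrate, use \eqref{eq:im} for the boundary terms, and add \eqref{eq:im} and \eqref{eq:re}. This yields
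\[
 \norm{w'}_{L^2}^2+\sum_\pm\abs{\eta_\pm}\abs{w(\pm3)}^2\lesssim R:=\ip\mu F_*w_*+F_*^2 .
\]
As $w_*^2\lesssim\norm{w'}_{L^2}^2+\abs{w(\pm3)}^2$ for either sign, we obtain $\abs{\eta_\pm}w_*^2\lesssim\ip\mu R$.

Next, $N_*^2-N^2$ is nonnegative and does not vanish identically. Hence $w_*^2\lesssim\norm{w'}_{L^2}^2+\int(N_*^2-N^2)\abs w^2$. By \eqref{eq:re},
\[
 \mu^2\!\int(N_*^2-N^2)\abs w^2=\mu^2(N_*^2-\lambda^2)\!\int\abs w^2-\!\int q\abs w^2\lesssim\max_\pm\abs{\eta_\pm}^2w_*^2+F_*w_* .
\]
Therefore $\mu^2w_*^2\lesssim\ip\mu^2R$, and altogether $\mu\kappa\,w_*^2\lesssim\ip\mu^3(F_*w_*+F_*^2)$. Since $\mu\kappa\lesssim\ip\mu^2$, the claim follows.
\end{proof}

Fix an even function $Y\in C^\infty(\R)$ with $Y=0$ on $[-1,1]$, $Y=\abs y-2$ for $\abs y\ge3$, and $0\le Y\le\abs y-1$ for $\abs y\ge1$. Let $\varsigma=\sigma_\pm$ for $\pm y>0$. The index $\iota\in\{+,-\}$ denotes the side from which a wave comes in, and for given $\iota$ we restrict to $\abs\lambda<N_\iota$. The function
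\[
 \phi_\iota^0=\mathbf 1_{\{\iota y>0\}}\frac{\sin(\mu\sigma_\iota Y)}{\sigma_\iota}
\]
is smooth in $y$. The error $F=(\phi^0_\iota)''+q\phi^0_\iota$ vanishes unless $1\le\iota y\le3$, where
\begin{equation}\label{eq:F}
 F=\mu Y''\cos(\mu\sigma_\iota Y)+\mu^2\sigma_\iota(1-Y'^2)\sin(\mu\sigma_\iota Y).
\end{equation}
Let $w$ be the outgoing solution of $-w''-qw=F$, and define
\[
 \phi_\iota=\phi_\iota^0+w,\qquad E_\iota=\pi^{-1}e^{i\xi x}\phi_\iota(y),\qquad dm=\sigma_\iota\,\mu\,d\mu\,d\lambda .
\]
Then $-\Delta E_\iota=\mu^2N^2E_\iota$, and $2\sigma_\iota\phi_\iota$ is the scattering solution whose incoming wave has modulus one. We usually omit the index $\iota$ from $E$.

A \emph{symbol of order} $k\in\{0,1\}$ is a function $b(y,\mu,\lambda)$ that is smooth away from the thresholds, is independent of $y$ on each half-line $\pm y\ge3$, and for all $j,l\ge0$ has $\partial_y^lD^jb$ continuous with
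\[
 \abs{\partial_y^lD^jb}\preceq\kappa^{-k},\qquad \abs{\partial_y^lD^j\partial_\lambda b}\preceq\smin^{-1}\kappa^{-k-1}.
\]
Since $\kappa\preceq1$, symbols of order $0$ also have order $1$. Multiplication by $\mu$, $\lambda$ or $\sigma_\pm$ preserves the order. We call a kernel $K$ \emph{admissible} if
\begin{equation}\label{eq:adm}
 K(z,\mu,\lambda)=e^{i\mu\lambda x}\Big(b\,e^{i\mu\varsigma Y}+c\,\frac{\sin(\mu\sigma_\iota Y)}{\sigma_\iota}\Big),
\end{equation}
where $b$ has order $1$, and $c$ has order $0$ and vanishes for $\iota y\le0$.

\begin{lemm}\label{lem:adm}
The components of $E$, $\mu^{-1}\nabla E$ and $\mu^{-2}\nabla^2E$ are admissible. If $K$ is admissible, then so are $\partial_xK$, $\partial_yK$, $N^2K$ and $(D-S)K$.
\end{lemm}

\begin{proof}
By \eqref{eq:F}, $\mu^{-1}F$ is a symbol of order $0$. Lemma \ref{lem:ode} thus gives $\abs w\preceq\kappa^{-1}$ on $[-3,3]$. We now differentiate the boundary value problem. We have $Dq=2q$, $D\eta_\pm=\eta_\pm$ and $\abs q+\abs{\eta_\pm}\lesssim\mu\kappa$, so by induction $\abs{D^jw}\preceq\kappa^{-1}$. Similarly, $\abs{\partial_\lambda q}+\abs{\partial_\lambda\eta_\pm}\preceq\mu\smin^{-1}$ gives $\abs{D^j\partial_\lambda w}\preceq\smin^{-1}\kappa^{-2}$. The identity
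\[
 \mu^{-1}w'(y)=i\sigma_+w(3)+\mu^{-1}\int_y^3(F+qw)
\]
gives the same bounds for $\mu^{-1}w'$, and the equation gives them for higher derivatives in $y$.

It follows that $b=we^{-i\mu\varsigma Y}$ is a symbol of order $1$. For $\iota y\ge-1$ this is clear, because $\varsigma Y$ is real there. For $\iota y\le-1$ we have $b=w(-\iota)e^{i\mu\varsigma(\abs y-1-Y)}$, and the exponential is bounded. The same argument applies to $\mu^{-1}w'$. Moreover $\mu^{-1}(\phi^0_\iota)'=\mathbf 1_{\{\iota y>0\}}Y'\cos(\mu\sigma_\iota Y)$, and
\begin{equation}\label{eq:cos}
 \cos(\mu\sigma_\iota Y)=e^{i\mu\sigma_\iota Y}-i\sigma_\iota\,\frac{\sin(\mu\sigma_\iota Y)}{\sigma_\iota}.
\end{equation}
Together with $\mu^{-1}\partial_xE=i\lambda E$ and $\mu^{-2}\partial_y^2E=(\lambda^2-N^2)E$, this proves the first claim.

The second claim follows from \eqref{eq:cos} and the identities $(D-S)(\mu\lambda x)=0$ and $(D-S)(\mu\varsigma Y)=\mu\varsigma(Y-yY')$. Here we use that $Y'$ and $Y-yY'$ vanish near $0$ and are constant for $\pm y\ge3$.
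\end{proof}

For a function $g$ and a vector field $v$ we set
\[
 \cF g=\int g\,\overline E\,dz,\qquad \cG v=\mu^{-1}\!\int v\cdot\nabla^\perp\overline E\,dz,\qquad \cU(v,g)=\frac{1}{\sqrt2}(\cG v\pm\cF g).
\]
Thus $\cU(v,g)$ has four components, indexed by $\iota$ and by the sign $\pm$. We let $\Lambda$ be multiplication by $\pm\lambda$. We also need the differential operator
\[
 \cA(v,g)=\big(-\nabla^\perp(N^{-2}\curl v),\,-\Delta(N^{-2}g)\big).
\]

\begin{lemm}\label{lem:U}
The map $\cU$ is an isometry from $\cH$ into $L^2(dm)$, and
\[
 \cU\mathbb P=\cU,\qquad \cU\cL=i\Lambda\,\cU,\qquad \cU\cA=\mu^2\cU .
\]
Moreover, for every admissible $K$ there is $C$ such that
\begin{equation}\label{eq:L2}
 \Big\lVert\ip\mu^{-C}\!\int G\,\overline K\,dz\Big\rVert_{L^2(dm)}\lesssim\norm G_{L^2}.
\end{equation}
\end{lemm}

\begin{proof}
We first show that $\sum_\iota\int\abs{\cF g}^2dm=\int N^{-2}\abs g^2$. This is the classical eigenfunction expansion for sound waves in a layered medium \cite{Wil}, and we recall the computation. For $\xi\neq 0$ the operator $N^{-2}(\xi^2-\partial_y^2)$ is self-adjoint on $L^2(N^2dy)$ and bounded below by $\xi^2/N_*^2$. It has no eigenvalues, since an eigenfunction would vanish on the half-line where $N=N_*$. By Lemma \ref{lem:ode}, its resolvent has continuous boundary values away from the thresholds, given by outgoing solutions. If $w$ is outgoing and $-w''-qw=F\in C_c^\infty$, then by Green's formula the amplitude of $w$ at $\iota\infty$ has modulus $\mu^{-1}\abs{\int F\phi_\iota}$. Hence
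\[
 \Im\int w\bar F=\sum_{\iota:\,\abs\lambda<N_\iota}\frac{\sigma_\iota}\mu\Big\lvert\int F\phi_\iota\Big\rvert^2 .
\]
The Green function is symmetric, so we may replace $\phi_\iota$ by $\bar\phi_\iota$. Stone's formula and Plancherel's theorem in $x$ now give the claim.

For $v=\nabla^\perp\psi$ with $\psi\in C_c^\infty$ we have $\cG v=\mu\cF(N^2\psi)=\mu^{-1}\cF(-\Delta\psi)$. Therefore $\norm{\cG v}^2_{L^2(dm)}=-\int\psi\Delta\bar\psi=\norm v_{L^2}^2$, and $\cU$ is an isometry. The three identities follow by integration by parts. For instance, $\cG(-ge_2)=i\lambda\cF g$ and $\cF(N^2v_2)=i\lambda\cG v$.

To prove \eqref{eq:L2} we use that $\abs{\sigma_\pm}^{-1}\mu\,d\mu\,d\lambda=N_\pm^{-2}d\xi\,d\abs{\eta_\pm}$. On the strip $\abs y\le3$ we have $\abs K^2\sigma_\iota\preceq\sigma_\iota^{-1}$. There it suffices to apply Plancherel in $x$ and Cauchy--Schwarz in $y$, since $\ip\mu^{-2}$ is integrable in $\eta_\iota$. On each half-plane $\pm y\ge3$, the kernel is a sum of terms $a(\mu,\lambda)e^{i\mu(\lambda x\pm\varsigma Y)}$ with $\abs a^2\sigma_\iota\preceq\abs\varsigma^{-1}$. If $\varsigma$ is real we use Plancherel. If it is imaginary, only the decaying exponential occurs, and we use Plancherel in $x$ and the boundedness of the Laplace transform on $L^2(0,\infty)$.
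\end{proof}

In particular $e^{t\cL}=\cU^*e^{it\Lambda}\cU$ on $\cH$, and each component of $\cU^*h$ is a sum of integrals $\int hK\,dm$ with admissible $K$.

\subsection{Dispersive Estimate}
The phases in \eqref{eq:adm} are
\begin{equation}\label{eq:phase}
 \Phi=\mu(\lambda x\pm\varsigma Y),\qquad \Im\Phi\ge0,
\end{equation}
where the minus sign occurs only for real $\varsigma$. They satisfy $D\Phi=\Phi$ and $\abs{1-i\Phi}\ge\ip\Phi$. They also satisfy $d\preceq\ip\Phi$, where
\[
 d=d(z,\mu,\lambda)=\big\langle\mu(\abs{\lambda x}-\abs{\varsigma y})\big\rangle .
\]
Negative powers of $d$ localize to the beams along which waves of frequency $\lambda$ travel.

\begin{lemm}\label{lem:beam}
Let $\varphi$ be the polar angle of $z$. Then
\begin{gather}
 \int_0^{2\pi}d^{-2}\,d\varphi+\int_{-N_*}^{N_*}d^{-2}\,\frac{d\lambda}{\abs\varsigma}\preceq\ip{\mu r}^{-1},\label{eq:beam1}\\
 \frac{\abs x}r\preceq\abs\varsigma+\frac d{\ip{\mu r}},\qquad \abs\varsigma\preceq\frac{\abs x}r+\frac d{\ip{\mu r}}.\label{eq:beam2}
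\end{gather}
\end{lemm}

\begin{proof}
For $\abs z\le1$ there is nothing to prove. Otherwise, let $\varphi',\vartheta\in[0,\pi/2]$ be the polar angles of $(\abs x,\abs y)$ and $(\abs\lambda,\abs\varsigma)$. The second vector has length comparable to $1$, so $d\sim\ip{\mu r(\varphi'+\vartheta-\pi/2)}$. Moreover $\vartheta$ is piecewise monotone in $\lambda$, with $\abs{\partial_\lambda\vartheta}=(\lambda^2+\abs\varsigma^2)^{-1}N_\pm^2/\abs\varsigma\sim\abs\varsigma^{-1}$. This gives \eqref{eq:beam1}. The bounds \eqref{eq:beam2} follow from $\abs{\cos\varphi'-\sin\vartheta}\le\abs{\varphi'+\vartheta-\pi/2}$.
\end{proof}

For functions $h(\mu,\lambda)$ on $(0,\infty)\times(-N_\iota,N_\iota)$ and an integer $k_0$ we define
\[
 \norm h_X=\sum_{j\le3}\sup_{\mu>0}\ip\mu^{k_0}\Big(\mu^{4\delta}\norm{\sigma_\iota D^jh}_{L^\infty_\lambda}+\mu^{1+16\delta}\norm{D^jh}_{H_\lambda^{1/2+\delta}}\Big).
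\]
No condition is imposed at the endpoints $\pm N_\iota$. We will also use a weight that records the improved spatial decay near the vertical axis,
\[
 V(z)=r^{-1+8\delta}\Big(\frac{\abs x}r+r^{-1/2}\Big).
\]

\begin{prop}\label{prop:disp}
Let $K$ be admissible and let $k_0$ be large enough. For $\norm h_X\le1$ put
\[
 F(t,z)=\int e^{\pm it\lambda}hK\,dm,\qquad \Psi(t,z)=\int e^{\pm it\lambda}\mu^{-1}hK\,dm .
\]
Then for all $T\ge1$
\begin{equation}\label{eq:time}
 \norm{\Gamma^{\le1}F}_{L^2([T,2T];L^\infty)}\lesssim T^{-1/2},\qquad \norm\Psi_{L^2([T,2T];L^\infty)}\lesssim T^{-1/2+17\delta},
\end{equation}
and for all $t$ and $z$
\begin{equation}\label{eq:space}
 \abs F\lesssim\min\{r^{-1},V(z)\},\qquad \abs\Psi\lesssim r^{-1+4\delta}.
\end{equation}
\end{prop}

\begin{proof}
We treat the sign $+$; the other is the same.

\emph{1. Localization:} Let $F_\alpha$ be the part of $F$ obtained by inserting a smooth dyadic cutoff $\chi(\mu/\alpha)$, $\alpha\in2^{\mathbb Z}$. By \eqref{eq:adm}, $\sigma_\iota K$ is a sum of terms $ae^{i\Phi}$, where $\Phi$ is as in \eqref{eq:phase} and $a$ is a symbol of order $0$ with
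\[
 \abs{D^ja}\preceq\min\{1,\sigma_\iota/\abs\varsigma\}.
\]
We will integrate by parts in $\mu$ by means of $e^{i\Phi}=(1-i\Phi)^{-1}(1-D)e^{i\Phi}$. All powers of $\ip\mu$ that are lost in this way are absorbed by $\ip\mu^{-k_0}$.

\emph{2. Decay in space:} Three integrations by parts give
\[
 \abs{F_\alpha}\lesssim\ip\alpha^C\sum_{j\le3}\iint_{\mu\sim\alpha}d^{-3}\abs{D^jh}\min\{1,\sigma_\iota/\abs\varsigma\}\,d\lambda\,\mu\,d\mu .
\]
We estimate this in two ways. We can use the first part of the $X$ norm and \eqref{eq:beam1}. Or we can use the second part, the embedding $H^{1/2+\delta}\subset L^\infty$, and both \eqref{eq:beam1} and \eqref{eq:beam2}. The result is
\begin{equation}\label{eq:piece1}
 \abs{F_\alpha}\lesssim\ip\alpha^{-5}\ip{\alpha r}^{-1}\min\Big\{\alpha^{2-4\delta},\ \alpha^{1-16\delta}\Big(\frac{\abs x}r+\frac1{\ip{\alpha r}}\Big)\Big\}.
\end{equation}

\emph{3. Decay in time:} We extend $h(\mu,\cdot)$ to $\R$ by a fixed bounded linear extension operator for $H^{1/2+\delta}$, and write $h(\mu,\lambda)=\int\check h(\mu,\tau)e^{-i\tau\lambda}d\tau$. Put
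\[
 p(\tau)=\sum_{j\le2}\int_{\mu\sim\alpha}\abs{D^j\check h(\mu,\tau)}\,\frac{d\mu}\mu .
\]
By Minkowski's inequality, $P:=\norm{\ip\tau^{1/2+\delta}p}_{L^2}\lesssim\alpha^{-1-16\delta}\ip\alpha^{-k_0}$. Each term of $F_\alpha$ has the form
\[
 \int_\R\int_{-N_\iota}^{N_\iota}e^{i(t-\tau)\lambda}J(\lambda,\tau,z)\,d\lambda\,d\tau,\qquad J=\int ae^{i\Phi}\,\check h(\mu,\tau)\,\chi(\mu/\alpha)\,\mu\,d\mu .
\]
Write $\Phi=\mu\Phi_1(\lambda)$. Clearly $\abs J\lesssim\ip\alpha^C\alpha^2p(\tau)$, and two integrations by parts give
\[
 \abs{\partial_\lambda J}\lesssim\ip\alpha^C\alpha^2p(\tau)\Big(\frac1{\smin(\smin+\alpha)}+\frac{\alpha\abs{\Phi_1'}}{\ip{\alpha\Phi_1}^2}\Big).
\]
The first term in the bracket has integral $\lesssim\log(2+\alpha^{-1})$. The second has integral $\lesssim1$, because $\Re\Phi_1$ and $\Im\Phi_1$ have a bounded number of intervals of monotonicity. (For constant coefficients, a bound of this kind appears in \cite{DMX}.) One integration by parts in $\lambda$ therefore yields
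\[
 \norm{F_\alpha(t)}_{L^\infty}\lesssim\ip\alpha^C\alpha^{2-\delta}\int\frac{p(\tau)}{\ip{t-\tau}}\,d\tau .
\]
Let $t\in[T,2T]$. The region $\tau\notin[T/2,4T]$ contributes at most $CT^{-1}\norm p_{L^1}\lesssim T^{-1}P$ to the integral. By Young's inequality, the contribution of the remaining region has $L^2([T,2T])$ norm $\lesssim T^{-1/2-\delta}\log(2+T)P$. Hence
\begin{equation}\label{eq:piece2}
 \norm{F_\alpha}_{L^2([T,2T];L^\infty)}\lesssim\ip\alpha^{-5}\alpha^{1-17\delta}\,T^{-1/2}.
\end{equation}
The same bound holds for $\nabla F_\alpha$ by Lemma \ref{lem:adm}. It also holds for $SF_\alpha$: we have $SK=DK-K'$ with $K'$ admissible, and we can move $D$ onto $\chi h$, which uses the third derivative in the $X$ norm.

\emph{4. Summation:} The corresponding pieces of $\Psi$ obey \eqref{eq:piece1} and \eqref{eq:piece2} with an additional factor $\alpha^{-1}$. Summing \eqref{eq:piece2} gives the first estimate in \eqref{eq:time}. For the second we use \eqref{eq:piece2} when $\alpha\ge T^{-1}$, and the first alternative in \eqref{eq:piece1} otherwise. That alternative also gives $\abs F\lesssim r^{-1}$ and $\abs\Psi\lesssim r^{-1+4\delta}$. Finally, using it for $\alpha\le r^{-1/2}$ and the second alternative for $\alpha>r^{-1/2}$ gives $\abs F\lesssim V$.
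\end{proof}

From now on $k_0$ is fixed, so that Proposition \ref{prop:disp} applies to $E$ and to the kernels of $\cU^*$.

\subsection{Estimates for Sources}
We next bound the transform of a function in terms of its size along beams. Let
\[
 \ell_0=\kappa^{-1}+\mathbf 1_{\{\iota y>0\}}\min\{\mu r,\sigma_\iota^{-1}\},\qquad \ell_1=\kappa^{-1}+\mu r,
\]
and note that $\sigma_\iota\ell_0\le2$.

\begin{lemm}\label{lem:source}
Let $K$ be admissible, $G\in C_c^\infty(\R^2)$ and $h=\int G\overline K\,dz$. Then for $j\le3$
\[
 \abs{D^jh}\preceq\int\abs{S^{\le6}G}\,\ell_0\,d^{-3}\,dz,\qquad \abs{D^j\partial_\lambda h}\preceq\smin^{-1}\!\int\abs{S^{\le6}G}\,\ell_0\ell_1\,d^{-3}\,dz .
\]
\end{lemm}

\begin{proof}
The transpose of $S$ is $S_*=-S-2$. By Lemma \ref{lem:adm},
\begin{equation}\label{eq:DS}
 D^j\!\int G\overline K\,dz=\int(S_*^jG)\overline K\,dz+\sum_{i<j}\int(S^iG)\overline{K_{ij}}\,dz
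\end{equation}
with admissible $K_{ij}$. It thus suffices to treat $j=0$ using only $S^{\le3}G$.

We claim that $K$ and $\partial_\lambda K$ are sums of terms $ae^{i\Phi}$, where $\Phi$ is as in \eqref{eq:phase} or equals $\mu\lambda x$, and $d\preceq\ip\Phi$ on the support of $a$. The amplitudes satisfy $\abs{S^la}\preceq\ell_0$ in the case of $K$, and $\abs{S^la}\preceq\smin^{-1}\ell_0\ell_1$ in the case of $\partial_\lambda K$.

For the first term of \eqref{eq:adm} this follows from the symbol bounds and $\abs{S^l\partial_\lambda\Phi}\lesssim\mu r\smin^{-1}$. The second term and its $\lambda$ derivative are split by a smooth cutoff in $\mu\sigma_\iota Y$. Where $\mu\sigma_\iota Y\le2$, we take $\Phi=\mu\lambda x$ and regard
\[
 \frac{\sin(\mu\sigma_\iota Y)}{\sigma_\iota}=\mu Y\,\frac{\sin(\mu\sigma_\iota Y)}{\mu\sigma_\iota Y}
\]
as part of the amplitude. Here $\mu Y\lesssim\min\{\mu r,\sigma_\iota^{-1}\}$, and $\partial_\lambda$ applied to the last quotient costs a factor $\mu r\sigma_\iota^{-1}$. Where $\mu\sigma_\iota Y\ge1$, we expand the sine into exponentials and use $\sigma_\iota^{-1}\le\mu r$. This proves the claim.

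In all cases $\beta:=i(S\Phi-\Phi)$ satisfies $\abs{S^l\beta}\lesssim\mu$, and
\[
 e^{i\Phi}=(1-i\Phi)^{-1}(1+\beta-S)e^{i\Phi}.
\]
Three integrations by parts in $z$ produce the factor $\ip\Phi^{-3}\preceq d^{-3}$.
\end{proof}

The nonlinearity at time $t\ge1$ will turn out to be bounded by the minimum $g_t$ of the three functions
\begin{equation}\label{eq:g}
\begin{gathered}
 g^{(1)}=r^{-2+4\delta}(t+r)^{-1+2\delta},\qquad g^{(2)}=r^{-1}(t+r)^{-2+19\delta},\\
 g^{(3)}=r^{-1}V(z)\,(t+r)^{-1+19\delta}.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:source}
Let $K$ be admissible and $t\ge1$. Suppose that $G$ is smooth with $\abs{S^{\le6}G}\le g_t$, and let $h=\int G\overline K\,dz$. Then for $j\le3$
\begin{align}
 \abs{\sigma_\iota D^jh}&\preceq A:=\min\{t^{-1+6\delta},\,\mu^{-1}t^{-19/10}\},\label{eq:A}\\
 \norm{e^{\pm it\lambda}D^jh}_{H_\lambda^{1/2+\delta}}&\preceq\mu^{-1-16\delta}\,t^{-1-\delta}.\label{eq:Hs}
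\end{align}
\end{prop}

\begin{proof}
Since $g_t\in L^1$, we may truncate $G$ by a smooth function of $z/R$ and let $R\to\infty$ at the end. Thus Lemma \ref{lem:source} applies. We use $dz=r\,dr\,d\varphi$ with $r\ge1$.

First, $\int g^{(1)}dz\lesssim t^{-1+6\delta}$. By \eqref{eq:beam1},
\[
 \int g^{(2)}d^{-3}\,dz\preceq\mu^{-1}\int_1^\infty r^{-1}(t+r)^{-2+19\delta}\,dr\lesssim\mu^{-1}t^{-19/10}.
\]
Hence $\int g_t\,d^{-3}dz\preceq A$, which proves \eqref{eq:A}.

For the derivative in $\lambda$ we note that
\[
 \ell_0\ell_1\lesssim\mu^{-2}+r+\mathbf 1_{\{\iota y>0\}}\,\mu r\min\{\mu r,\sigma_\iota^{-1}\}.
\]
The first term contributes $\mu^{-2}A$ to $\int g_t\ell_0\ell_1d^{-3}dz$. Using $g^{(2)}$ and \eqref{eq:beam1}, the second contributes at most $\mu^{-1}t^{-9/10}$. For the third we use $g^{(3)}$, \eqref{eq:beam1} and \eqref{eq:beam2}. Up to a power of $\ip\mu$, its contribution is bounded by
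\begin{multline*}
 \int_1^\infty r^{-1+8\delta}(t+r)^{-1+19\delta}\min\{\mu r,\sigma_\iota^{-1}\}\Big(\sigma_\iota+\frac1{\mu r}+r^{-1/2}\Big)dr\\
 \preceq\int_1^\infty r^{-1/2+8\delta}(t+r)^{-1+19\delta}\,dr\lesssim t^{-2/5}.
\end{multline*}
Since $tA\le\mu^{-1}t^{-9/10}$, the function $f=e^{\pm it\lambda}D^jh$ satisfies
\[
 \abs f\preceq\smin^{-1}A,\qquad \abs f+\abs{\partial_\lambda f}\preceq\smin^{-1}\big(\mu^{-2}A+\mu^{-1}t^{-2/5}\big).
\]
It is also continuous across the thresholds. Let $1/p=1/2+\delta$ and $\theta=1/2+2\delta$. By interpolation and Sobolev embedding, and since $\smin^{-1}\in L^p$,
\[
 \norm f_{H^{1/2+\delta}}\lesssim\norm f_{L^p}^{1-\theta}\norm f_{W^{1,p}}^\theta\preceq\mu^{-1-4\delta}A+\mu^{-1}t^{-11/10}.
\]
Here we used $\frac{19}{10}(1-\theta)+\frac25\theta>\frac{11}{10}$. Finally, the geometric mean of the two terms in $A$, with weights $1-12\delta$ and $12\delta$, gives $A\le\mu^{-12\delta}t^{-1-4\delta}$. This proves \eqref{eq:Hs}.
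\end{proof}

To recover the powers of $\ip\mu$ we use
\begin{equation}\label{eq:gain}
 \cU G=(1+\mu^2)^{-k}\,\cU(1+\cA)^kG,
\end{equation}
and the fact that all $\Gamma$ derivatives of the coefficients of $\cA$ are bounded. We fix $k$ so large that $2k-k_0$ exceeds the powers lost in Proposition \ref{prop:source} for the kernels of $\cU$. With $t=1$ we then obtain, for $M$ large enough,
\begin{equation}\label{eq:data}
 \norm{e^{-i\Lambda}\cU W_0}_X\lesssim\norm{r^MW_0}_{H^M}.
\end{equation}
By Proposition \ref{prop:disp}, localized solutions of the linearized equation thus decay like $t^{-1}$ in mean square over dyadic time intervals.

\subsection{Sharpness of the Dispersive Estimate}
No nonzero solution of the linearized equation decays faster.

\begin{prop}\label{prop:sharp}
For every nonzero $W\in\cH$ there is $C>0$ such that
\[
 \liminf_{t\to\infty}\norm{e^{t\cL}W}_{L^2(\abs z\le Ct)}>0 .
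\]
In particular, $\liminf_{t\to\infty}t\norm{e^{t\cL}W}_{L^\infty}>0$.
\end{prop}

\begin{proof}
Choose a smooth $h$ with compact support away from $\mu=0$ and the thresholds, such that $\norm{h-\cU W}_{L^2(dm)}\le\frac12\norm W_\cH$. On the support of $h$ the map $(\mu,\lambda)\mapsto(\mu\lambda,\mu\abs\varsigma)$ is a local diffeomorphism. Hence the phases $\pm t\lambda+\Phi$ have gradient of modulus $\gtrsim\abs z$ when $\abs z\ge Ct$, $t\geq1$ and $C$ is large. They have nonnegative imaginary part, so two integrations by parts give $\cU^*e^{it\Lambda}h=O(\abs z^{-2})$ in this region. Since $\cU^*$ is a contraction, the $\cH$ norm of $e^{t\cL}W$ over $\{\abs z\ge Ct\}$ is at most $\frac12\norm W_\cH+O(t^{-1})$. The full norm is conserved, and the claim follows.
\end{proof}

\section{Energy Estimates}\label{sec:energy}
From here on it is convenient to place the initial time at $t=1$. For Schwartz data, the energy method gives a unique maximal solution of \eqref{eq:W} that lies in $C^1([1,T^*);H^l)$ for all $l$. It can be continued as long as $\int\norm W_{W^{1,\infty}}dt$ is finite (see \cite{CN} and \eqref{eq:E0} below).

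We record two qualitative properties, valid on compact subintervals of $[1,T^*)$. First, $S^jW\in C^1_tH^l$ for all $j$ and $l$. Indeed, $e^{-\tau}W(t,e^\tau z)$ solves \eqref{eq:pert} with coefficient $N(e^\tau y)$, and both this coefficient and the data depend smoothly on $\tau$.

Second, $W=O(r^{-2+\delta})$. To see this, write the velocity equation as
\[
 \partial_tu+u\cdot\nabla u=-\mathbb P(\rho e_2)+(1-\mathbb P)(u\cdot\nabla u).
\]
For $0\le\nu<2-2/p$, the operator $\mathbb P$ is bounded on $L^p$ with the Muckenhoupt weights $\min\{r,R\}^{\nu p}$, uniformly in $R$ \cite[Chapter V]{St}. Gr\"onwall's lemma gives $r^\nu W\in L^p$, and for large $p$ interpolation with $W^{1,\infty}$ gives the pointwise bound. Consequently $u=\nabla^\perp\psi$ for a unique stream function $\psi=O(r^{-1+\delta})$.

The field $S$ does not commute with $\cL$, but $D$ commutes with $\Lambda$. The next lemma shows that the two agree to leading order.

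\begin{lemm}\label{lem:comm}
For $n\ge1$ write $D^n\cU G=\cU S_*^nG+\cR_nG$, where $S_*=-S-2$. For every $l\geq0$ there is $C=C(n,l)$ such that
\[
 \norm{\ip\mu^l\cR_nG}_{L^2(dm)}\lesssim\norm{S^{\le n-1}G}_{H^C}.
\]
\end{lemm}

\begin{proof}
By density we may take $G\in C_c^\infty$. Put $G'=(1+\cA)^iG$, so that $\cU G=(1+\mu^2)^{-i}\cU G'$. By \eqref{eq:DS}, $D^n\cU G$ equals $(1+\mu^2)^{-i}\cU S_*^nG'$ plus terms of the form
\[
 O(\ip\mu^{-2i})\int(S^jG')\overline K\,dz,\qquad j<n,
\]
where the admissible kernels $K$ do not depend on $i$. For $i$ large, \eqref{eq:L2} gives the desired bound for these terms. Moreover,
\[
 S_*^nG'=(1+\cA)^iS_*^nG+\sum_{j<n}P_jS^jG,
\]
where the $P_j$ are differential operators of order at most $2i$ with bounded coefficients. The first summand produces $\cU S_*^nG$, and the others obey the desired bound when $2i\ge l$.
\end{proof}

We will use two interpolation inequalities:
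\begin{align}
 \norm{S^{\le n-1}G}_{H^l}&\lesssim\norm{S^{\le n}G}_{L^2}^{1-1/n}\norm G_{H^{nl}}^{1/n},\label{eq:int1}\\
 \norm{S^if\,S^jg}_{L^2}&\lesssim\norm f_{L^\infty}\norm{S^{\le i+j}g}_{L^2}+\norm g_{L^\infty}\norm{S^{\le i+j}f}_{L^2}.\label{eq:int2}
\end{align}
Both are one-dimensional, since $S$ is the derivative in the logarithm of the radius. For \eqref{eq:int1}, interpolate on each dyadic annulus in Fourier space and sum with H\"older's inequality. For \eqref{eq:int2}, apply the usual Gagliardo--Nirenberg product estimate along rays on each dyadic annulus in physical space.

\begin{lemm}\label{lem:energy}
Let $n\ge2$. There are $M$ and $\epsilon_*>0$ with the following property. Put $a(t)=\norm{\Gamma^{\le1}W(t)}_{L^\infty}$, let $T_0<T^*$, and suppose that $\norm{r^MW(1)}_{H^M}\le\epsilon\le\epsilon_1\le\epsilon_*$ and
\[
 \int_{[T,2T]\cap[1,T_0]}a(t)^2\,dt\le\frac{\epsilon_1^2}T\qquad\text{for all }T\ge1 .
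\]
Then $\norm{\Gamma^{\le n-1}W(t)}_{L^\infty}\lesssim\epsilon\,t$ for $1\le t\le T_0$.
\end{lemm}

\begin{proof}
Let $L$ be a large integer, to be chosen depending on $n$. The assumption implies $\int_1^ta\lesssim\epsilon_1(1+\log t)$.

\emph{1. Sobolev norms:} On divergence-free pairs $\cA$ is elliptic, so
\[
 \cE_0:=\norm{(1+\cA)^LW}_\cH\sim\norm W_{H^{2L}}.
\]
By Lemma \ref{lem:U}, $\cA$ commutes with $\cL$. The commutator $[(1+\cA)^L,u\cdot\nabla]W$ is bounded in $L^2$ by $C\norm W_{W^{1,\infty}}\cE_0$. Also $\abs{\ip{u\cdot\nabla G,G}_\cH}\lesssim\norm u_{L^\infty}\norm G_{L^2}^2$ for real $G$. Hence
\begin{equation}\label{eq:E0}
 \frac d{dt}\cE_0\lesssim\norm W_{W^{1,\infty}}\cE_0,\qquad\text{so that}\qquad \cE_0(t)\lesssim\epsilon\,t^{C\epsilon_1}.
\end{equation}

\emph{2. The scaling field:} Let $\cE_n=\norm{D^n\cU W}_{L^2(dm)}$ and $\cE=\cE_0+\cE_n$. The field $S_*^nu$ is divergence-free. So for $L$ large, Lemma \ref{lem:comm} and \eqref{eq:int1} give $\cE\sim\cE_0+\norm{S^{\le n}W}_{L^2}$. Since $\partial_t\cU W=i\Lambda\cU W+\cU Q$,
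\[
 \frac12\frac d{dt}\cE_n^2=\ip{S_*^nQ,S_*^nW}_\cH+\Re\ip{\cU S_*^nQ,\cR_nW}+\Re\ip{\cR_nQ,D^n\cU W}.
\]
We have $S_*^nQ=-u\cdot\nabla S_*^nW+Q_n$, where $Q_n$ is a linear combination of products $S^ju\cdot S^i\nabla W$ with $i+j\le n$ and $i\le n-1$. For $j\ge1$ we apply \eqref{eq:int2} to $Su$ and $\nabla W$. Together with \eqref{eq:int1} this gives $\norm{Q_n}_{L^2}\lesssim a\cE$. The first term is therefore $O(a\cE^2)$.

In the second term we write $u\cdot\nabla S_*^nW=\div(u\,S_*^nW)$ and move the derivative onto the kernel. Then \eqref{eq:L2} gives $\norm{\ip\mu^{-C}\cU S_*^nQ}_{L^2(dm)}\lesssim a\cE$. By Lemma \ref{lem:comm} and \eqref{eq:int1} we have $\norm{\ip\mu^C\cR_nW}_{L^2(dm)}\lesssim\cE$. So this term is $O(a\cE^2)$ as well.

For the third term, Lemma \ref{lem:comm} and \eqref{eq:int2} provide $C_n$, independent of $L$, with
\[
 \norm{\cR_nQ}_{L^2(dm)}\lesssim\norm W_{W^{C_n,\infty}}\norm{S^{\le n-1}W}_{H^{C_n}}\lesssim a^{1-\theta}\cE_0^\theta\cdot\cE^{1-1/n}\cE_0^{1/n},
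\]
where $\theta=C_n/(2L-2)$. Altogether,
\[
 \frac d{dt}\cE^{1/n}\lesssim a\,\cE^{1/n}+a^{1-\theta}\cE_0^{\theta+1/n}.
\]

\emph{3. Conclusion:} We have $\int_1^ta^{1-\theta}\lesssim t^\theta$. By Gr\"onwall's lemma and \eqref{eq:E0}, it follows that $\cE(t)\lesssim\epsilon\,t^{n\theta+C\epsilon_1}$. We choose $L$ so large that $n\theta\le\frac12$ and $2L\ge n(n+1)$. We then take $M\ge2L+n$, and $\epsilon_*$ so small that $C\epsilon_*\le\frac12$. The claim now follows from \eqref{eq:int1} and Sobolev embedding.
\end{proof}

\section{Global Stability for the Inviscid Boussinesq System}\label{sec:global}
We can now state and prove the main result.

\begin{thm}[Asymptotic stability of non-uniform stratifications]\label{thm:main}
Let $N>0$ satisfy \eqref{H} and let $s\ge4$. There are $M\in\mathbb N$ and $\epsilon_0,C>0$ such that the following holds. If $W_0=(u_0,\rho_0)$ is a Schwartz function with $\div u_0=0$ and
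\[
 \epsilon:=\norm{\ip z^MW_0}_{H^M}\le\epsilon_0,
\]
then the solution $W=(u,\rho)$ of \eqref{eq:pert} with $W(0)=W_0$ exists and is smooth for all $t\ge0$. Moreover:
\begin{enumerate}
 \item $\norm{W(t)}_{H^s}\le C\epsilon$ for all $t\ge0$.
 \item $\norm{W(t)}_{W^{1,\infty}}\to0$ as $t\to\infty$, and for all $T\ge1$
 \[
  \Big(\frac1T\int_T^{2T}\norm{W(t)}_{W^{1,\infty}}^2\,dt\Big)^{1/2}\le\frac{C\epsilon}T .
 \]
 \item There is $W_\infty\in H^s\cap\cH$ with $\norm{W(t)-e^{t\cL}W_\infty}_{H^s}\le C\epsilon^2\ip t^{-9/10}$.
 \item If $W_0\ne0$, then $\liminf_{t\to\infty}t\norm{W(t)}_{L^\infty}>0$.
\end{enumerate}
\end{thm}

\begin{rema}
By (1), the total density remains strictly decreasing in $y$ when $\epsilon$ is small, so the fluid never overturns. The threshold $\epsilon_0$ depends on $N$, and we claim no uniformity as $N$ approaches a constant. In that limit the linear decay rate drops to $t^{-1/2}$ by \cite{EW}. Some condition excluding waveguides is also natural: if $N$ exceeds both $N_+$ and $N_-$ somewhere, there are trapped modes, which spread in the horizontal direction only.
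\end{rema}

The proof is a bootstrap argument for the quantities in Proposition \ref{prop:disp}. Lemma \ref{lem:energy} transfers their decay to higher derivatives, and the structure of the nonlinearity then allows us to apply Proposition \ref{prop:source}.

\begin{proof}
We may assume that $s$ is an even integer, and we again shift the initial time to $t=1$. With $k$ as in \eqref{eq:gain}, put $n_1=\max\{2k+7,s+1\}$ and fix $n$ with $4n_1\le\delta(n-1)$. Let $M$ be large enough for \eqref{eq:data} and Lemma \ref{lem:energy}.

\emph{1. The bootstrap assumption:} For $T_0<T^*$ let $I_T=[T,2T]\cap[1,T_0]$ and
\begin{align*}
 \cN(T_0)={}&\sup_{T\ge1}\Big(T^{1/2}\norm{\Gamma^{\le1}W}_{L^2(I_T;L^\infty)}+T^{1/2-17\delta}\norm\psi_{L^2(I_T;L^\infty)}\Big)\\
 &+\sup_{1\le t\le T_0}\ \sup_z\Big(r\abs W+V^{-1}\abs W+r^{1-4\delta}\abs\psi\Big).
\end{align*}
By the qualitative properties listed in section \ref{sec:energy}, $\cN$ is finite and continuous, and $\cN(1)\lesssim\epsilon$. We assume that $\cN(T_0)\le\epsilon_1$, where $\epsilon\le\epsilon_1\le\epsilon_*$, and will show that
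\begin{equation}\label{eq:boot}
 \cN(T_0)\lesssim\epsilon+\epsilon_1^2 .
\end{equation}
The function
\[
 \gamma(t)=1+\epsilon_1^{-1}\big(t\norm{W(t)}_{L^\infty}+t^{1-17\delta}\norm{\psi(t)}_{L^\infty}\big)
\]
satisfies $\int_{I_T}\gamma^2\,dt\lesssim T$. By assumption, $\abs W\lesssim\epsilon_1\gamma\,\omega_W$ and $\abs\psi\lesssim\epsilon_1\gamma\,\omega_\psi$, where
\[
 \omega_W=\min\{(t+r)^{-1},V\},\qquad \omega_\psi=\min\{(t+r)^{-1+17\delta},r^{-1+4\delta}\}.
\]

\emph{2. Higher derivatives:} We claim that
\begin{equation}\label{eq:high}
 \abs{\Gamma^{\le n_1}W}\lesssim\epsilon_1\gamma\,(t+r)^\delta\omega_W,\qquad \abs{\Gamma^{\le n_1}\psi}\lesssim\epsilon_1\gamma\,(t+r)^\delta\omega_\psi .
\end{equation}
Let $g$ be $W$ or $\psi$. Fix $(t,z)$ and consider
\[
 \Theta(\tau,z')=g(t,e^\tau z+z'),\qquad \abs\tau\le1,\quad\abs{z'}\le1 .
\]
At the origin, $\partial_\tau^j\partial_{z'}^\alpha\Theta=S^j\partial^\alpha g(t,z)$. The weight $\omega_g$ changes only by a bounded factor on this set, so $\abs\Theta\lesssim\epsilon_1\gamma\,\omega_g(t,z)$. By Lemma \ref{lem:energy} and $\nabla^\perp\psi=u$, the derivatives of $\Theta$ of order $n-1$ are $O(\epsilon_1tr)$. Since $\omega_g\gtrsim(t+r)^{-2}$, the ratio of this bound to the previous one is $O((t+r)^4)$. The Landau--Kolmogorov inequality thus bounds the derivatives of order at most $n_1$ by
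\[
 C\epsilon_1\gamma\,\omega_g\,(t+r)^{4n_1/(n-1)}.
\]
This proves \eqref{eq:high}.

\emph{3. The null structure:} We have $Q=-\{\psi,W\}$. From the identity
\[
 \abs z^2\{f,g\}=(z\cdot\nabla^\perp f)\,Sg+Sf\,(z^\perp\cdot\nabla g),\qquad z^\perp=(-y,x),
\]
we obtain $\abs{\{f,g\}}\lesssim r^{-1}\abs{\Gamma f}\abs{\Gamma g}$. Moreover $S\{f,g\}=\{Sf,g\}+\{f,Sg\}-2\{f,g\}$, so the $\Gamma$ derivatives of $Q$ are again sums of brackets. Comparing \eqref{eq:high} with \eqref{eq:g}, we find
\begin{equation}\label{eq:Q}
 \abs{\Gamma^{\le n_1-1}Q}\lesssim\epsilon_1^2\gamma^2\,r^{-1}(t+r)^{2\delta}\omega_\psi\,\omega_W\le\epsilon_1^2\gamma^2g_t .
\end{equation}

\emph{4. The source in the $X$ norm:} We now show that
\begin{equation}\label{eq:QX}
 \norm{e^{-it\Lambda}\cU Q(t)}_X\lesssim\epsilon_1^2\gamma(t)^2\,t^{-1-\delta}.
\end{equation}
For the second part of the $X$ norm this follows from \eqref{eq:Q}, \eqref{eq:gain} and \eqref{eq:Hs}. For $\mu\ge1$ the first part is controlled by the second.

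For $\mu\le1$ we use the divergence form $Q=-\div(uW)$. By \eqref{eq:high},
\[
 \abs{S^{\le6}(uW)}\lesssim\epsilon_1^2\gamma^2(t+r)^{-2+2\delta}.
\]
We may truncate $uW$ at radius $R$, because the terms in which the divergence falls on the cutoff tend to $0$ in $L^1$. After an integration by parts, $\cU Q$ is $\mu$ times a sum of integrals of $uW$ against $\mu^{-1}\nabla E$ and $\mu^{-2}\nabla^2E$. These kernels are admissible. By Lemma \ref{lem:source} and \eqref{eq:beam1}, for $j\le3$,
\[
 \abs{\sigma_\iota D^j\cU Q}\lesssim\epsilon_1^2\gamma^2\,\mu\int_1^\infty(t+r)^{-2+2\delta}\,\frac{r\,dr}{\mu r}\lesssim\epsilon_1^2\gamma^2\,t^{-1+2\delta}.
\]
By \eqref{eq:A}, the left side is also $\lesssim\epsilon_1^2\gamma^2\mu^{-1}t^{-19/10}$. The geometric mean of the two bounds, with weights $1-4\delta$ and $4\delta$, is at most $C\epsilon_1^2\gamma^2\mu^{-4\delta}t^{-1-\delta}$. This proves \eqref{eq:QX}.

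\emph{5. Closing the bootstrap:} By Duhamel's formula,
\[
 W(t)=\cU^*e^{it\Lambda}\Big(e^{-i\Lambda}\cU W_0+\int_1^te^{-it'\Lambda}\cU Q(t')\,dt'\Big).
\]
The stream function is given by the same formula as $u$, with the kernel $\mu^{-1}\nabla^\perp E$ replaced by $\mu^{-1}E$. Indeed, the resulting function has the correct gradient, and it vanishes at infinity by \eqref{eq:space}. We apply Proposition \ref{prop:disp} for each $t'$ and use Minkowski's inequality, \eqref{eq:data} and \eqref{eq:QX}. This gives
\[
 \cN(T_0)\lesssim\epsilon+\epsilon_1^2\int_1^{T_0}\gamma(t)^2\,t^{-1-\delta}\,dt\lesssim\epsilon+\epsilon_1^2,
\]
which is \eqref{eq:boot}.

Now take $\epsilon_1$ to be a large constant multiple of $\epsilon$, and $\epsilon_0$ small. By continuity, $\cN(T_0)\le\epsilon_1$ for all $T_0<T^*$. In particular $\norm W_{W^{1,\infty}}$ is integrable on bounded intervals, so $T^*=\infty$. The averaged decay estimate in (2) follows as well.

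\emph{6. Scattering and the lower bound:} By \eqref{eq:Q} and the definition of $g^{(2)}$, we have $\norm{Q(t)}_{H^s}\lesssim\epsilon^2\gamma^2t^{-19/10}$. The group $e^{t\cL}$ is unitary on $\cH$ and commutes with $\cA$, so it is uniformly bounded on $H^s\cap\cH$. Duhamel's formula now gives (1) and (3). It follows that $\partial_tW$ is bounded in $H^{s-1}\subset W^{1,\infty}$. Hence the square integrable function $\norm{W(t)}_{W^{1,\infty}}$ is Lipschitz and tends to zero, which completes (2).

Finally, the energy
\[
 \int\Big(\frac12\abs u^2+\int_{\bar\varrho(y)}^{\bar\varrho(y)+\rho}\big(y-\bar\varrho^{-1}(\zeta)\big)\,d\zeta\Big)dz
\]
is conserved and comparable to $\norm W_{L^2}^2$. Therefore $W_\infty\ne0$ if $W_0\ne0$. By (3) and Proposition \ref{prop:sharp}, the $L^2$ norm of $W(t)$ on a disc of radius $Ct$ stays bounded below as $t\to\infty$. This proves (4).
\end{proof}

\begin{thebibliography}{99}

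\bibitem{BBCD} J. Bedrossian, R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BFM} R. Bianchini, L. Franzoi and A. Maspero, \emph{Nonlinear instability of internal waves in the two-dimensional Boussinesq equations}, arXiv:2612.05988.

\bibitem{CCL} \'A. Castro, D. C\'ordoba and D. Lear, \emph{On the asymptotic stability of stratified solutions for the 2D Boussinesq equations with a velocity damping term}, Math. Models Methods Appl. Sci. 29 (2019).

\bibitem{CN} D. Chae and H.-S. Nam, \emph{Local existence and blow-up criterion for the Boussinesq equations}, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997).

\bibitem{DMX} A. Del Zotto, L. Melzi and H. Xiang, \emph{Extended stability timescales for the 2D3C rotating stratified Boussinesq equations}, arXiv:2610.37013.

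\bibitem{DK} R. Donninger and J. Krieger, \emph{A vector field method on the distorted Fourier side and decay for wave equations with potentials}, Mem. Amer. Math. Soc. 241 (2016).

\bibitem{EP} T. M. Elgindi and F. Pasqualotto, \emph{From instability to singularity formation in incompressible fluids}, arXiv:2310.19780.

\bibitem{EW} T. M. Elgindi and K. Widmayer, \emph{Sharp decay estimates for an anisotropic linear semigroup and applications to the surface quasi-geostrophic and inviscid Boussinesq systems}, SIAM J. Math. Anal. 47 (2015).

\bibitem{GPR} P. Germain, F. Pusateri and F. Rousset, \emph{The nonlinear Schr\"odinger equation with a potential in dimension 1}, arXiv:1704.00061.

\bibitem{GPW} Y. Guo, B. Pausader and K. Widmayer, \emph{Global axisymmetric Euler flows with rotation}, Invent. Math. 231 (2023).

\bibitem{JK} C. Jurja and H. Ko, \emph{The effect of linear stratification on the stability of a rest state in the 2D inviscid Boussinesq system}, arXiv:2508.04514.

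\bibitem{JW} C. Jurja and K. Widmayer, \emph{Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation}, arXiv:2408.15154.

\bibitem{KPY} A. Kiselev, J. Park and Y. Yao, \emph{Small scale formation for the 2-dimensional Boussinesq equation}, Anal. PDE 18 (2025).

\bibitem{Kl} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23, Amer. Math. Soc., 1986.

\bibitem{PW} F. Pusateri and K. Widmayer, \emph{On the global stability of a beta-plane equation}, Anal. PDE 11 (2018).

\bibitem{RT} X. Ren and G. Tian, \emph{Global solutions to the Euler--Coriolis system}, arXiv:2405.18390.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Wan} R. Wan, \emph{Long time stability for the dispersive SQG equation and Boussinesq equations in Sobolev space $H^s$}, Commun. Contemp. Math. 22 (2020).

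\bibitem{Wil} C. H. Wilcox, \emph{Sound Propagation in Stratified Fluids}, Applied Mathematical Sciences 50, Springer, 1984.

\end{thebibliography}

\end{document}
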